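\documentclass{amsart}
\usepackage{amsmath,amssymb,enumitem,hyperref}
\newtheorem*{thm}{Theorem}
\newtheorem*{prop}{Proposition}
\newtheorem*{lem}{Lemma}
\newtheorem*{cor}{Corollary}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\sP}{\mathsf{P}}
\newcommand{\sC}{\mathsf{C}}
\newcommand{\en}{\mathsf{e}}
\newcommand{\bD}{\mathbf{D}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\CC}{CC}
\DeclareMathOperator{\Ssupp}{SS}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Wt}{Wt}

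\title[Finite--dimensional representations of Coulomb branches]{The finite--dimensional representations of quantized quiver Coulomb branches}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $Q$ be a finite quiver, possibly with loops and multiple arrows, and let $\cA$ be the quantized Coulomb branch of a gauge theory attached to $Q$, with arbitrary complex masses. We classify the finite--dimensional irreducible representations of $\cA$. Their highest weights are exactly the Hilbert functions of irreducible representations of the framed preprojective algebra, filtered by the total mass of paths. The proof has two ingredients. One is a perturbation of the masses, which places the perverse sheaves controlling $\cA$--modules in a larger family indexed by real weights. The other is a convexity argument. It shows that, on the larger family, the characteristic cycle map is bijective and preserves the distance from the set of weights to every central point.
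\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{}
Let $Q$ be a finite quiver with a dimension vector and a framing. Braverman, Finkelberg and Nakajima \cite{BFN1} attach to these an algebra $\cA$, the quantized Coulomb branch. It depends on one complex parameter for each arrow, called its mass. Truncated shifted Yangians \cite{BFN2,Wee} and spherical cyclotomic rational Cherednik algebras \cite{KN} are of this form.

The first question about the representations of such an algebra is which simple highest weight modules are finite--dimensional. The answer is known for several families of quivers, by methods particular to each family. In this paper we answer it for all quivers, dimension vectors, framings and masses.

\subsection{}
We recall the known cases. When the gauge group is a torus, the finite--dimensional simple modules correspond to bounded regions of a hyperplane arrangement \cite{MV}. In type $\mathsf{A}$ they were classified by Brundan and Kleshchev \cite{BK}. Kamnitzer, Tingley, Webster, Weekes and Yacobi \cite{KTWWY1,KTWWY2} treated bipartite simply--laced graphs, with only the masses of the framing allowed to vary. They describe category $\mathcal{O}$ and its finite--dimensional objects through KLRW algebras and product monomial crystals. For cyclotomic Cherednik algebras, which correspond to the Jordan quiver, Shan and Vasserot \cite{SV} counted the finite--dimensional simple modules, proving a conjecture of Etingof, and Losev \cite{Los} determined their labels.

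For an arbitrary Coulomb branch, Webster \cite{WebGT} has shown that the simple weight modules correspond to the simple summands of certain direct images $\cS_\gamma$, one for each weight $\gamma$. A diagrammatic version for quivers is given in \cite{KWWY}. Thus a simple module is finite--dimensional if and only if its sheaf occurs in only finitely many $\cS_\gamma$. This leaves open which highest weights have that property.

\subsection{}
There are two difficulties in going beyond the known cases.
\begin{enumerate}[label=(O\arabic*)]\itemsep3pt
\item The crystal operators attached to the vertices of $Q$ do not detect finite--dimensionality. For the Jordan quiver one already needs the additional Heisenberg action of \cite{SV}.
\item The sheaf of a simple module has a singular support with, in general, several components. A highest weight produces a component which is generically stable, and a lowest weight produces one which is generically costable. It is not clear that a single component has both properties.
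\end{enumerate}

\subsection{}
We prove that $\gamma$ is the highest weight of a finite--dimensional irreducible $\cA$--module if and only if it is the Hilbert function of an irreducible representation of the framed preprojective algebra (Theorem \ref{ssec:main}). No crystal or categorical action is used. Instead, we show that the characteristic cycle map is an isomorphism compatible with stability and with costability at once (Theorem \ref{ssec:cc} and Corollary \ref{ssec:bounded}). A dimension count then resolves (O2).

The form of the answer agrees with symplectic duality \cite{BLPW,WebK}, which should exchange finite--dimensional modules on one side with modules of full support on the other.

\subsection{}
Several ingredients come from earlier work. Sheaves attached to real masses are those of Webster's weighted KLR algebras \cite{WebW,WebO}. Without masses they are Lusztig's sheaves \cite{Lus1}, whose characteristic cycles were studied by Kashiwara and Saito \cite{KaSa} and by Hennecart \cite{Hen}; that case is an input to our proof. For category $\mathcal{O}$ of a symplectic resolution with isolated fixed points, the characteristic cycle map is bijective by \cite[Thm.~6.5]{BLPW}. Our stratification is modelled on those of Kempf and Kirwan \cite{Kem,Kir}, and on the use of Harder--Narasimhan filtrations in \cite{BKT,TW}. The labelling of Lagrangian components by graded quiver varieties goes back to Nakajima \cite{Nak}.

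\subsection{}
We close with three comments on the scope of the result.
\begin{enumerate}[label=(F\arabic*)]\itemsep3pt
\item Nothing is assumed about the masses or the geometry. The Coulomb branch need not be conical or admit a symplectic resolution.
\item Theorem \ref{ssec:main} also lists the highest weights of all simple modules, finite--dimensional or not. We do not claim this list as new. It is the one predicted by the Hikita--Nakajima conjecture \cite{KTWWY1}, whose version at $\hbar=0$ is established for all quivers in \cite{OAI}; see \cite{VV} for arguments passing from $\hbar=0$ to $\hbar=1$. We prove it independently, because the criterion for finite--dimensionality rests on the same count.
\item We give no new formula for dimensions, and we do not treat Coulomb branches with symmetrizers.
\end{enumerate}

\section{Main results}

In this section we state the classification and explain the method of proof.

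\subsection{}\label{ssec:notation}
Let $Q$ be a finite quiver with vertices $I\sqcup\{\infty\}$ and arrows $\Omega$, none of which ends at $\infty$. Let $V$ be a finite--dimensional complex vector space graded by the vertices, with $V_\infty=\C$. As in \cite{CB}, the arrows leaving $\infty$ encode the framing. Set
\[
G=\prod_{i\in I}GL(V_i),\qquad N=\bigoplus_{e\in\Omega}\Hom(V_{s(e)},V_{t(e)}).
\]
Choose bases of the $V_i$. Let $\ft_\Z\subset\ft_\R\subset\ft\subset\g$ be the diagonal matrices with integer, real and complex entries, and let $W$ be the Weyl group. We view $\gamma\in\ft$ as an endomorphism of $V$ which vanishes on $V_\infty$. We write $|\gamma|$ for its trace and $V(r)$ for its $r$--eigenspace.

For $m\in\C^\Omega$, let $\cA$ be the quantized Coulomb branch of $(G,N)$, with $\hbar=1$ and with the parameters of the flavour torus $(\C^\times)^\Omega$ specialized to $m$. Our normalization is fixed in Section \ref{ssec:webster}. The algebra $\cA$ contains $\C[\ft]^W$. A \emph{weight module} is a finitely generated $\cA$--module on which this subalgebra acts locally finitely. Its weights are the points of $\ft/W$ with nonzero generalized eigenspace. A weight $\gamma$ is \emph{highest} if it maximizes $\operatorname{Re}|\gamma|$. Every nonzero finite--dimensional module is a weight module and has a highest weight.

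\subsection{Profiles}\label{ssec:profile}
The space $M=N\oplus N^*$ consists of the representations $z=(z_h)_{h\in\Omega\sqcup\Omega^*}$ of the double of $Q$ on $V$. Let $\mu:M\to\g^*\cong\g$ be the moment map. The points of $\mu^{-1}(0)$ are the representations of the preprojective algebra, that is, those with $\sum_{e\in\Omega}[z_e,z_{e^*}]=0$.

Give the opposite arrows the masses
\begin{equation}\label{eq:dualmass}
m_{e^*}=-1-m_e .
\end{equation}
For a path $p$ in the double, let $m(p)$ be the sum of the masses of its arrows and let $z_p$ be the corresponding composite. For $r\in\C$, set
\[
F^r_z=\sum_{p\,:\ r-m(p)\in\Z_{\geqslant0}}z_p(V_\infty),\qquad
F^r_\gamma=\bigoplus_{k\in\Z_{\geqslant0}}V(r-k),
\]
where $p$ runs over the paths starting at $\infty$, including the trivial one. We say that $z\in\mu^{-1}(0)$ has \emph{profile} $\gamma\in\ft$ if $F^r_z=F^r_\gamma$ for all $r$. The multiplicity of $r$ as an eigenvalue of $\gamma$ on $V_i$ is then $\dim(F_z^r/F_z^{r-1})_i$. In other words, $\gamma$ is the Hilbert function of $z$ for the filtration by mass.

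\subsection{The classification}\label{ssec:main}
\begin{thm}
Let $Q$, $V$ and $m\in\C^\Omega$ be arbitrary, and let $\gamma\in\ft$.
\begin{enumerate}[font=\upshape]\itemsep3pt
\item There is a simple weight module with highest weight $\gamma$ if and only if $\gamma$ is the profile of some $z\in\mu^{-1}(0)$. This module $L(\gamma)$ is then unique, and it has no other highest weight.
\item $L(\gamma)$ is finite--dimensional if and only if $\gamma$ is the profile of some irreducible representation $z\in\mu^{-1}(0)$.
\end{enumerate}
Consequently, the finite--dimensional irreducible $\cA$--modules are in bijection with the $W$--orbits of profiles of irreducible representations of the preprojective algebra on $V$.
\end{thm}

The representations with a given profile form an irreducible variety (Lemma \ref{ssec:irreducible}). The condition in (2) can therefore be tested at one general point of it.

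\subsection{The method}
We first reduce to integral masses and weights. Simple modules then correspond to simple perverse sheaves $\cP$ on $N$. If $z$ lies in the singular support of $\cP$, every weight of the module is the type of a filtration of $V$ compatible with $z$. An irreducible $z$ admits only finitely many such types. This gives the implication ``if'' in Theorem \ref{ssec:main} (2).

For the converse, we add a small irrational number to each mass and allow all real weights. This does not change the sheaves attached to integral weights, but it adds new ones. Near any real weight, the enlarged family looks like the family of Lusztig sheaves of an \emph{acyclic} quiver.

Now fix a central point $c\in\ft_\R$. Filter the simple sheaves, and the Lagrangian components which may occur in their singular supports, by the distance from $c$ to their sets of weights. The graded pieces of both filtrations are computed near the closest weight, hence on an acyclic quiver. It follows that the characteristic cycle map is a filtered isomorphism. Sending $c$ to infinity in two opposite directions compares highest and lowest weights with stability and costability.

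\subsection{Outline of the paper}
Section \ref{sec:coulomb} recalls the passage from $\cA$--modules to perverse sheaves. Section \ref{sec:real} introduces the enlarged family. The theorem on characteristic cycles is proved in Section \ref{sec:cc}, and Theorem \ref{ssec:main} is deduced from it in Section \ref{sec:proof}. Section \ref{sec:examples} contains consequences and examples.

\section{Coulomb branches and perverse sheaves}\label{sec:coulomb}

\subsection{Cyclic representations}\label{ssec:cyclic}
Call $z\in M$ \emph{cyclic} if $V_\infty$ generates $V$. Call it \emph{cocyclic} if every nonzero subrepresentation contains $V_\infty$; equivalently, every nonzero homogeneous vector has a nonzero image under some path ending at $\infty$. These are the two standard stability conditions, and both are open. Since $\dim V_\infty=1$, a representation is irreducible if and only if it is cyclic and cocyclic.

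\subsection{Reduction to integral masses}\label{ssec:integral}
Fix a coset $\gamma^0+\ft_\Z\subset\ft$. For $\kappa\in\C/\Z$, let $V_{i,\kappa}$ be the sum of the eigenspaces of $\gamma^0$ on $V_i$ with eigenvalue in $\kappa$. Let $Q'$ be the quiver whose vertices are the pairs $(i,\kappa)$ with $V_{i,\kappa}\neq0$, with distinguished vertex $(\infty,0)$, and with an arrow
\[
(e,\kappa):(s(e),\kappa)\to(t(e),\kappa'),\qquad \kappa'=\kappa+m_e,
\]
whenever both ends are vertices. Choose representatives $\dot\kappa\in\C$ with $\dot0=0$, and give this arrow the mass $m_e+\dot\kappa-\dot\kappa'\in\Z$.

Subtracting $\dot\kappa$ on each $V_{i,\kappa}$ identifies the coset with $\ft_\Z$. Under this identification, $W$--conjugacy becomes conjugacy under the Weyl group of $(Q',V)$. A representation whose profile lies in the coset is $\C/\Z$--graded. It is therefore the same thing as a representation of the preprojective algebra of $Q'$ with the corresponding integral profile. Cyclicity and cocyclicity are conditions on paths from and to $\infty$, so they have the same meaning for $Q$ and $Q'$. Hence so does irreducibility.

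From now on we replace $Q$ by $Q'$, and $G,N,W,m$ by the corresponding objects for $Q'$. The algebra $\cA$ remains the original one.

\subsection{Simple weight modules}\label{ssec:webster}
For $\gamma\in\ft_\Z$, let $P_\gamma\subset G$ be the stabilizer of the filtration $F_\gamma$, and set
\[
N_\gamma^{\leqslant0}=\{x\in N: x_eF^r_\gamma\subset F_\gamma^{r+m_e}\text{ for all }e,r\}.
\]
Let $\cS_\gamma$ be the direct image of the constant sheaf under the proper map $G\times_{P_\gamma}N^{\leqslant0}_\gamma\to N$. By the decomposition theorem, it is a direct sum of shifts of simple perverse sheaves. We say that a simple perverse sheaf \emph{occurs} in a complex if one of its shifts is a direct summand.

\begin{thm}[Webster]
The weights of a simple weight $\cA$--module lie in the image of a single coset of $\ft_\Z$. The simple weight modules belonging to the coset fixed above are in bijection with the simple perverse sheaves $\cP$ which occur in $\cS_\gamma$ for some $\gamma\in\ft_\Z$. The dimension of the $\gamma$--weight space of the module is the number of times $\cP$ occurs in $\cS_\gamma$.
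\end{thm}

This is \cite[Thm.~B and \S4]{WebGT}, combined with the description of simple modules over convolution algebras in \cite[\S8.6]{CG}. It fixes our normalization: other conventions differ by signs and by adding constants to the masses. It is the only property of $\cA$ that we use.

\section{Sheaves attached to real masses}\label{sec:real}

The masses \eqref{eq:dualmass} of the opposite arrows play no role in this section and the next.

\subsection{Data}\label{ssec:data}
A \emph{datum} is a triple $\bD=(Q,V,m)$ as in Section \ref{ssec:notation}, with $m\in\R^\Omega$, such that no oriented cycle of $Q$ has total mass zero. It is \emph{massless} if $m=0$. In that case $Q$ is acyclic.

An element $\lambda=(\gamma,u)\in\ft_\R\oplus\R$ acts on $N$ by
\[
(\lambda x)_e=\gamma x_e-x_e\gamma-u\,m_ex_e,
\]
on $N^*$ by the dual action, and on $\g$ by $\operatorname{ad}\gamma$. We identify $\gamma\in\ft_\R$ with $(\gamma,1)$. If $A$ is one of $N,N^*,M,\g$, we write $A_\lambda^d$ for the $d$--eigenspace, and $A_\lambda^{\leqslant0}$, $A_\lambda^{<0}$ for the evident sums. The symplectic form pairs $M^d_\lambda$ with $M_\lambda^{-d}$, and the polarization of $\mu$ maps $M_\lambda^d\times M_\lambda^{d'}$ to $\g_\lambda^{d+d'}$. For $z\in M_\lambda^{\leqslant0}$, we denote by $z_0$ its component in $M_\lambda^0$.

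Let $G_\lambda\subset P_\lambda$ be the connected subgroups with Lie algebras $\g_\lambda^0\subset\g_\lambda^{\leqslant0}$, and let $W_\lambda$ be the Weyl group of $G_\lambda$. Set
\begin{gather*}
\pi:X_\lambda=G\times_{P_\lambda}N_\lambda^{\leqslant0}\to N,\qquad \cS_\lambda=\pi_*\C,\\
C_\lambda=N_\lambda^{\leqslant0}\oplus(N^*)_\lambda^{<0},\qquad
\Lambda_\lambda=G\cdot\big(C_\lambda\cap\mu^{-1}(0)\big).
\end{gather*}
Here $C_\lambda$ is the conormal bundle of $N_\lambda^{\leqslant0}$. The set $\Lambda_\lambda$ is closed, since $G/P_\lambda$ is projective. It contains the singular support $\Ssupp(\cS_\lambda)$, by \cite[Prop.~5.4.4]{KaSc}.

\subsection{Weights}\label{ssec:weights}
The eigenvalues of $\gamma\in\ft_\R$ on $\g$ and $N$ are affine functions of $\gamma$ with integral linear parts. Their signs partition $\ft_\R$ into finitely many relatively open convex polyhedra, which we call \emph{faces}. Both $\cS_\gamma$ and $\Lambda_\gamma$ depend only on the face of $\gamma$, and do not change when $\gamma$ is conjugated by $W$.

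Let $\sP$ be the finite set of simple perverse sheaves which occur in some $\cS_\gamma$, $\gamma\in\ft_\R$. Let $\Lambda=\bigcup_{\gamma\in\ft_\R}\Lambda_\gamma$, and let $\sC$ be the set of its irreducible components. For $\cP\in\sP$, $z\in\Lambda$ and $Z\in\sC$, define subsets of $\ft_\R$ by
\begin{gather*}
\Wt(\cP)=\{\gamma:\cP\text{ occurs in }\cS_\gamma\},\\
\Wt(z)=\{\gamma:z\in\Lambda_\gamma\},\qquad \Wt(Z)=\{\gamma:Z\subset\Lambda_\gamma\}.
\end{gather*}
These are nonempty $W$--stable unions of faces. We have $\Wt(Z)=\Wt(z)$ for general $z\in Z$, and
\begin{equation}\label{eq:wt}
z\in\Ssupp(\cP)\quad\Longrightarrow\quad\Wt(\cP)\subset\Wt(z).
\end{equation}

\subsection{Induction and restriction}\label{ssec:ind}
We work in equivariant derived categories. Let $q:N_\lambda^{\leqslant0}\to N_\lambda^0$ be the projection. For a $G_\lambda$--equivariant complex $\cG$ on $N_\lambda^0$, let $\widetilde\cG$ be the $G$--equivariant complex on $X_\lambda$ which restricts to $q^*\cG$ on $N_\lambda^{\leqslant0}$. Set
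\[
\Ind_\lambda\cG=\pi_*\widetilde\cG,\qquad
\Res_\lambda\cF=q_!\big(\cF|_{N_\lambda^{\leqslant0}}\big)[2\dim N_\lambda^{<0}].
\]
Let $\cS_{\lambda'|\lambda}$ be the complex on $N_\lambda^0$ defined like $\cS_{\lambda'}$, with $(G_\lambda,N_\lambda^0)$ in place of $(G,N)$. Throughout, $\eps$ denotes a sufficiently small positive number. The following lemma is standard.

\begin{lem}\leavevmode
\begin{enumerate}[font=\upshape]\itemsep3pt
\item $\Ind_\lambda\cS_{\lambda'|\lambda}\cong\cS_{\lambda+\eps\lambda'}$.
\item $\Res_\lambda\cS_{\lambda'}\cong\bigoplus_{w\in W_\lambda\backslash W/W_{\lambda'}}\cS_{w\lambda'|\lambda}[n_w]$ for some integers $n_w$.
\item If a simple perverse sheaf $\cP$ occurs in $\Ind_\lambda\cG$ for some $\cG$, then it occurs in $\Ind_\lambda\Res_\lambda\cP$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) The group $P_{\lambda+\eps\lambda'}$ is the preimage of $G_\lambda\cap P_{\lambda'}$ under $P_\lambda\to G_\lambda$, and $N^{\leqslant0}_{\lambda+\eps\lambda'}=q^{-1}(N_\lambda^0\cap N_{\lambda'}^{\leqslant0})$. The claim follows by base change.

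(2) Partition $\pi^{-1}(N_\lambda^{\leqslant0})\subset X_{\lambda'}$ according to the $P_\lambda$--orbits on $G/P_{\lambda'}$. The piece indexed by $w$ is the source of the map
\[
P_\lambda\times_{P_\lambda\cap P_{w\lambda'}}\big(N_\lambda^{\leqslant0}\cap N_{w\lambda'}^{\leqslant0}\big)\longrightarrow
G_\lambda\times_{G_\lambda\cap P_{w\lambda'}}\big(N_\lambda^{0}\cap N_{w\lambda'}^{\leqslant0}\big),
\]
which is a fibration in affine spaces. The direct image with proper supports of the constant sheaf of this piece on $N_\lambda^0$ is therefore a shift of $\cS_{w\lambda'|\lambda}$, and is pure of weight zero. By purity the resulting filtration splits, as in \cite[8.1.6 and \S9.2]{Lus2}.

(3) Forgetting from $P_\lambda$ to $G_\lambda$ is fully faithful, because the kernel of $P_\lambda\to G_\lambda$ is unipotent. Hence
\[
\Hom_G(\cF,\Ind_\lambda\cG)=\Hom_{G_\lambda}\big(\cF|_{N_\lambda^{\leqslant0}},q^*\cG\big)=\Hom_{G_\lambda}(\Res_\lambda\cF,\cG).
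\]
A split monomorphism $\cP\to\Ind_\lambda\cG[n]$ factors through the unit $\cP\to\Ind_\lambda\Res_\lambda\cP$. So the unit is also a split monomorphism.
\end{proof}

\subsection{Local data}\label{ssec:local}
For $\gamma\in\ft_\R$, let $Q^\gamma$ be the quiver whose vertices are the pairs $(i,r)$ with $V_i(r)\neq0$, with an arrow $(s(e),r)\to(t(e),r+m_e)$ whenever both ends are vertices. An oriented cycle in $Q^\gamma$ would give an oriented cycle of mass zero in $Q$. Hence $\bD^\gamma=(Q^\gamma,V,0)$ is a massless datum. Its group is $G_\gamma$ and its representation is $N_\gamma^0$.

We mark the objects attached to $\bD^\gamma$ with a superscript: $\cS^\gamma_\nu$, $C_\nu^\gamma$, $\Lambda^\gamma$, $\sP^\gamma$, $\sC^\gamma$. Since $(\gamma,1)$ acts by zero on $N^0_\gamma$ and $\g_\gamma^0$, we have $\cS_{(\gamma',u)|\gamma}=\cS^\gamma_{\gamma'-u\gamma}$. By Lemma \ref{ssec:ind} (1) and the definition of $C_\lambda$,
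\begin{equation}\label{eq:perturb}
\cS_{\gamma+\eps\nu}\cong\Ind_\gamma\cS^\gamma_\nu,\qquad
C_{\gamma+\eps\nu}=M_\gamma^{<0}\oplus C^\gamma_\nu
\qquad(\nu\in\ft_\R).
\end{equation}

\subsection{Massless data}\label{ssec:massless}
We write $\CC$ for the characteristic cycle. For a perverse sheaf it is an effective cycle whose support is the singular support.

\begin{prop}
Let $\bD$ be massless.
\begin{enumerate}[font=\upshape]\itemsep3pt
\item $\Lambda$ is the set of nilpotent representations in $\mu^{-1}(0)$. It has pure dimension $\dim N$, and $\CC:\Q\sP\to\Q\sC$ is an isomorphism.
\item If $z\in\Lambda\cap M_\nu^{\leqslant0}$, then $\nu$ lies in the closure of $\Wt(z)$.
\end{enumerate}
\end{prop}

\begin{proof}
For $z\in M_\nu^{\leqslant0}$, the element $z_0$ is the associated graded of $z$ for a filtration by subrepresentations. So $z$ is nilpotent if and only if $z_0$ is. If $z\in C_\nu$, then $z_0\in N$, and $z_0$ is nilpotent because $Q$ is acyclic. Conversely, a nilpotent $z$ strictly lowers a complete graded flag, so it is conjugate to an element of some $M_\nu^{<0}\subset C_\nu$. Thus $\Lambda$ is Lusztig's nilpotent variety, which has pure dimension $\dim N$ \cite[\S12]{Lus1}.

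The $\cS_\nu$ are the iterated inductions of constant sheaves, so $\sP$ is the set of Lusztig's simple perverse sheaves. Their characteristic cycles form a basis of the group of top--dimensional cycles on the nilpotent variety, by \cite[Thm.~1.1]{Hen}; see also \cite[Thm.~6.2.2]{KaSa}. This proves (1).

In (2), $z_0$ is nilpotent, so it lies in $\Lambda^\nu$ by (1) applied to $\bD^\nu$. If $\nu'$ is a weight of $z_0$ for $\bD^\nu$, then $\nu+\eps\nu'\in\Wt(z)$ by \eqref{eq:perturb}.
\end{proof}

\subsection{Direct images of cycles}\label{ssec:push}
For $X=X_\gamma$, consider the cotangent correspondence
\[
T^*X\xleftarrow{\ \alpha\ }X\times N^*\xrightarrow{\ \beta\ }T^*N=M .
\]
Characteristic cycles commute with proper direct images: $\CC(\pi_*\cF)=\pm\beta_*\alpha^!\CC(\cF)$, where $\alpha^!$ is the refined Gysin map and the sign is independent of $\cF$ (see \cite[Prop.~9.4.2]{KaSc} and \cite[\S2]{Hen}).

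Let $\widetilde Z\subset T^*X$ be an irreducible closed conic Lagrangian subvariety. The expected dimension of $\alpha^{-1}(\widetilde Z)$ is $\dim N$. A component of the expected dimension has positive intersection multiplicity \cite[Prop.~7.1]{Ful}. We obtain the following.

\begin{lem}
Let $U\subset M$ be open, and let $T=\alpha^{-1}(\widetilde Z)\cap\beta^{-1}(U)$. If $T$ is empty, then $\beta_*\alpha^![\widetilde Z]$ vanishes on $U$. If $T$ is irreducible of dimension $\dim N$ and $\beta$ is injective on $T$, then its restriction to $U$ is a positive multiple of $[\beta(T)]$.
\end{lem}

\section{The characteristic cycle map}\label{sec:cc}

\subsection{Main result}\label{ssec:cc}
Let $\bD$ be a datum. Equip $\ft_\R$ with the trace form, and fix a $W$--invariant element $c\in\ft_\R$, called the \emph{centre}. Define the \emph{energy} of $\gamma\in\ft_\R$ by $\en(\gamma)=\|\gamma-c\|^2$. The energy of $\cP\in\sP$, $z\in\Lambda$ or $Z\in\sC$ is the infimum of $\en$ on its set of weights. It takes finitely many values, and the sets $\{z\in\Lambda:\en(z)<t\}$ and $\{z\in\Lambda:\en(z)\leqslant t\}$ are closed.

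Write $\sP_t$ and $\sP_{\leqslant t}$ for the sheaves of energy $t$ and of energy at most $t$. Define $\sC_t$ and $\sC_{\leqslant t}$ similarly.

\begin{thm}
For every datum, $\Lambda$ has pure dimension $\dim N$. For every centre $c$ and every $t\in\R$, the characteristic cycle map restricts to an isomorphism
\[
\CC:\Q\sP_{\leqslant t}\xrightarrow{\ \sim\ }\Q\sC_{\leqslant t}.
\]
\end{thm}

The proof occupies Sections \ref{ssec:ss}--\ref{ssec:cc-proof}. We describe $\sC_t$ through the local data in Section \ref{ssec:strata}, and compute the leading terms of the cycles of induced sheaves in Section \ref{ssec:leading}. In Section \ref{ssec:reduction} we bound the size of $\sP_t$. An induction on massless data then completes the argument.

\subsection{Semistability}\label{ssec:ss}
Give $\bD^\gamma$ the centre $c-\gamma$. Its energy function is then
\begin{equation}\label{eq:energy}
\nu\longmapsto\en(\gamma+\nu)=\en(\gamma)+2\langle\nu,\gamma-c\rangle+\|\nu\|^2 .
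\end{equation}
The faces of $\bD^\gamma$ are cones. So a sheaf, point or component for $\bD^\gamma$ has energy at most $\en(\gamma)$. Equality holds if and only if $\langle\nu,\gamma-c\rangle\geqslant0$ for all its weights $\nu$. In that case we call it \emph{semistable}. We write $\sP^\gamma_{ss}$, $\Lambda^\gamma_{ss}$ and $\sC^\gamma_{ss}$ for the sets of semistable objects. The set $\Lambda^\gamma_{ss}$ is open in $\Lambda^\gamma$.

From \eqref{eq:perturb} and \eqref{eq:energy} we obtain two facts.
\begin{enumerate}[label=(S\arabic*)]\itemsep3pt
\item\label{S1} If $\cQ\in\sP^\gamma$, every simple sheaf occurring in $\Ind_\gamma\cQ$ belongs to $\sP$ and has energy at most $\en(\gamma)$. The inequality is strict if $\cQ$ is not semistable.
\item\label{S2} If $z\in M_\gamma^{\leqslant0}\cap\mu^{-1}(0)$ and $z_0\in\Lambda^\gamma$, then $z\in\Lambda$ and $\en(z)\leqslant\en(\gamma)$. The inequality is strict if $z_0$ is not semistable.
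\end{enumerate}

\subsection{The strata of $\Lambda$}\label{ssec:strata}
Consider the $P_\gamma$--stable variety
\[
Y_\gamma=\{z\in M_\gamma^{\leqslant0}\cap\mu^{-1}(0):z_0\in\Lambda^\gamma_{ss}\}.
\]

\begin{lem}\leavevmode
\begin{enumerate}[font=\upshape]\itemsep3pt
\item Let $z\in Y_\gamma$ and $g\in G$, and suppose that $gz\in M_{\gamma'}^{\leqslant0}$. Then $\en(\gamma')\geqslant\en(\gamma)$, with equality only if $\gamma'\in W\gamma$. If $\gamma'=\gamma$, then $g\in P_\gamma$.
\item $\Lambda$ is the disjoint union of the sets $GY_\gamma$, $\gamma\in\ft_\R/W$, of which finitely many are nonempty. The points of $GY_\gamma$ have energy $\en(\gamma)$, and $G\times_{P_\gamma}Y_\gamma\to GY_\gamma$ is bijective.
\item The map $Y_\gamma\to\Lambda^\gamma_{ss}$, $z\mapsto z_0$, is a tower of affine bundles of total rank $\dim M_\gamma^{<0}-\dim\g_\gamma^{<0}$.
\end{enumerate}
\end{lem}

\begin{proof}
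(1) By the Bruhat decomposition, $g=p'\dot wp$ with $p\in P_\gamma$, $p'\in P_{\gamma'}$ and $w\in W$. Then $y=pz$ lies in $Y_\gamma\cap M^{\leqslant0}_{w^{-1}\gamma'}$. Put $\nu=w^{-1}\gamma'-\gamma$. On $M^0_\gamma$ the elements $(w^{-1}\gamma',1)$ and $(\nu,0)$ act in the same way, so $y_0$ has only nonpositive $\nu$--degrees. By Proposition \ref{ssec:massless} (2) for $\bD^\gamma$, the element $\nu$ lies in the closure of $\Wt(y_0)$. As $y_0$ is semistable, $\langle\nu,\gamma-c\rangle\geqslant0$. Thus \eqref{eq:energy} gives
\[
\en(\gamma')=\en(\gamma+\nu)\geqslant\en(\gamma)+\|\nu\|^2 .
\]
Equality of the energies forces $\gamma'=w\gamma$. If $\gamma'=\gamma$, this means that $w\in W_\gamma$, and so $g\in P_\gamma$.

(2) A point of $Y_\gamma$ lies in $\Lambda$ and has energy $\en(\gamma)$, by \ref{S2} and (1). Conversely, let $z\in\Lambda$. Choose a face $\sigma\subset\Wt(z)$ and a point $\gamma\in\overline\sigma$ with $\en(\gamma)=\en(z)$. Then $\gamma$ is the point of $\overline\sigma$ nearest to $c$, so it belongs to a finite set. Choose $\nu$ with $\gamma+\nu\in\sigma$. Then $\gamma+\eps\nu\in\sigma$. By \eqref{eq:perturb}, after conjugating $z$ we may assume that $z\in M_\gamma^{<0}\oplus C_\nu^\gamma$. The degree zero part of the equation $\mu(z)=0$ is $\mu(z_0)=0$, so $z_0\in\Lambda^\gamma$. It is semistable by \ref{S2}. Hence $z\in Y_\gamma$. Disjointness and bijectivity follow from (1).

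(3) Write $z=z_0+\sum_{d>0}z_{-d}$. The component of $\mu(z)$ of degree $-d$ is $d\mu_{z_0}(z_{-d})$ plus terms involving only the $z_{-d'}$ with $0<d'<d$. It therefore suffices to show that
\[
d\mu_{z_0}:M_\gamma^{-d}\to\g_\gamma^{-d}
\]
is surjective for $d>0$ and $z_0\in\Lambda^\gamma_{ss}$. If $\xi\in\g_\gamma^d$ is orthogonal to its image, then $\xi z_0\in M_\gamma^d$ pairs to zero with $M_\gamma^{-d}$, so $\xi z_0=0$. Thus $\exp\xi$ fixes the point $z_0\in Y_\gamma$. By (1) we get $\exp\xi\in P_\gamma$, and so $\xi=0$.
\end{proof}

For $Z_0\in\sC^\gamma_{ss}$, let $Y_\gamma(Z_0)\subset Y_\gamma$ be the preimage of $Z_0$. It is irreducible and $P_\gamma$--stable. Since $\dim G/P_\gamma=\dim\g_\gamma^{<0}$, the lemma and Proposition \ref{ssec:massless} give
\[
\dim\big(G\times_{P_\gamma}Y_\gamma(Z_0)\big)=\dim N_\gamma^0+\dim M_\gamma^{<0}=\dim N .
\]
Let $\widehat Z_0$ be the closure of $GY_\gamma(Z_0)$. By part (2), these closures are distinct and cover $\Lambda$. Therefore $\Lambda$ has pure dimension $\dim N$, and $Z_0\mapsto\widehat Z_0$ is a bijection
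\begin{equation}\label{eq:components}
\bigsqcup_{\gamma\in\ft_\R/W,\ \en(\gamma)=t}\sC^\gamma_{ss}\xrightarrow{\ \sim\ }\sC_t .
\end{equation}
In particular, $\CC$ maps $\Q\sP$ to $\Q\sC$. By \eqref{eq:wt} it maps $\Q\sP_{\leqslant t}$ to $\Q\sC_{\leqslant t}$. Let
\[
\CC_t:\Q\sP_t\to\Q\sC_t
\]
be the associated graded map. It remains to prove that each $\CC_t$ is bijective. We write $\CC^\gamma_{ss}:\Q\sP^\gamma_{ss}\to\Q\sC^\gamma_{ss}$ for the graded map of $\bD^\gamma$ in energy $\en(\gamma)$.

\subsection{Leading terms of induced sheaves}\label{ssec:leading}
\begin{lem}
There are nonzero integers $k(Z_0)$, $Z_0\in\sC^\gamma_{ss}$, with the following property. If $\cQ\in\sP^\gamma$ and $\CC(\cQ)=\sum n(Z_0)[Z_0]$, then
\[
\CC(\Ind_\gamma\cQ)\equiv\sum_{Z_0\in\sC^\gamma_{ss}}k(Z_0)\,n(Z_0)\,[\widehat Z_0]
\]
modulo components of energy less than $\en(\gamma)$.
\end{lem}

\begin{proof}
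The complexes $\widetilde\cQ$ and $\cQ$ have the same pullback to $G\times N_\gamma^{\leqslant0}$, under smooth surjections with connected fibres. Hence $\CC(\widetilde\cQ)=\pm\sum n(Z_0)[\widetilde Z_0]$, where $\widetilde Z_0\subset T^*X_\gamma$ is the irreducible Lagrangian with the same pullback as $Z_0$. The sign does not depend on $\cQ$.

At $(1,x)$, the codifferential of the action map $G\times N_\gamma^{\leqslant0}\to N$ sends $y\in N^*$ to $\big(\mu(x,y),\,y|_{N_\gamma^{\leqslant0}}\big)$. This lies in the pullback of $Z_0$ exactly when $\mu(x,y)=0$, the form $y$ vanishes on $N_\gamma^{<0}$, and $(x_0,y_0)\in Z_0$. In the notation of Section \ref{ssec:push}, we conclude that
\[
\alpha^{-1}(\widetilde Z_0)=G\times_{P_\gamma}\{z\in M_\gamma^{\leqslant0}\cap\mu^{-1}(0):z_0\in Z_0\},
\]
and that $\beta$ is the action map on it.

Let $U$ be the complement in $M$ of $\{z\in\Lambda:\en(z)<\en(\gamma)\}$. By \ref{S2} and Lemma \ref{ssec:strata} (2), the part of $\alpha^{-1}(\widetilde Z_0)$ over $U$ is $G\times_{P_\gamma}Y_\gamma(Z_0)$ if $Z_0$ is semistable, and is empty otherwise. Now apply Lemma \ref{ssec:push}.
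\end{proof}

\subsection{Reduction to the local data}\label{ssec:reduction}
\begin{prop}
Suppose that $\CC^\gamma_{ss}$ is bijective for every $\gamma$ with $\en(\gamma)=t$. Then $\CC_t$ is bijective.
\end{prop}

\begin{proof}
The map $\CC_t$ is surjective by \ref{S1}, Lemma \ref{ssec:leading} and \eqref{eq:components}. It suffices to show that $\#\sP_t\leqslant\#\sC_t$.

Fix $\gamma$ with $\en(\gamma)=t$. For a direct sum $\cF$ of shifts of elements of $\sP$, let $a(\cF)$ be the number of simple summands of energy $t$, counted with multiplicity. For a direct sum $\cG$ of shifts of elements of $\sP^\gamma$, let $b(\cG)$ be the number of semistable simple summands.

\medskip\noindent\emph{Claim.} $a(\Ind_\gamma\cQ)=1$ for every $\cQ\in\sP^\gamma_{ss}$.
\medskip

First, $\CC^\gamma_{ss}(\cQ)\neq0$ by hypothesis. By Lemma \ref{ssec:leading}, the cycle of $\Ind_\gamma\cQ$ involves a component of energy $t$. Together with \eqref{eq:wt} and \ref{S1}, this gives $a(\Ind_\gamma\cQ)\geqslant1$.

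Next, let $\cP\in\sP_t$ occur in $\Ind_\gamma\cS^\gamma_\nu$. By Lemma \ref{ssec:ind} (2), $\Res_\gamma\cP$ is a direct sum of shifts of elements of $\sP^\gamma$. By Lemma \ref{ssec:ind} (3), $\cP$ occurs in the induction of one of them, which is semistable by \ref{S1}. So $b(\Res_\gamma\cP)\geqslant1$. These two estimates give
\begin{equation}\label{eq:sandwich}
b(\cS^\gamma_\nu)\leqslant a(\Ind_\gamma\cS_\nu^\gamma)\leqslant b(\Res_\gamma\Ind_\gamma\cS_\nu^\gamma).
\end{equation}

Put $\gamma'=\gamma+\eps\nu$, so that $W_{\gamma'}\subset W_\gamma$. By \eqref{eq:perturb} and Lemma \ref{ssec:ind} (2), the complex on the right of \eqref{eq:sandwich} is a direct sum of shifts of the $\cS^\gamma_{w\gamma'-\gamma}$, one for each $w\in W_\gamma\backslash W/W_{\gamma'}$. The trivial double coset contributes $\cS^\gamma_\nu$. For $w\notin W_\gamma$, the equality $\|w\gamma-c\|=\|\gamma-c\|$ gives
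\[
\langle w\gamma-\gamma,\gamma-c\rangle=-\tfrac12\|w\gamma-\gamma\|^2<0 .
\]
Hence $\langle w\gamma'-\gamma,\gamma-c\rangle<0$ for small $\eps$, and $\cS^\gamma_{w\gamma'-\gamma}$ has no semistable summand. The two ends of \eqref{eq:sandwich} are therefore equal. Every $\cQ\in\sP^\gamma_{ss}$ occurs in some $\cS_\nu^\gamma$, so the claim follows.

Finally, let $\cP\in\sP_t$. Choose a face $\sigma\subset\Wt(\cP)$ and $\gamma\in\overline\sigma$ with $\en(\gamma)=t$; the pair may be replaced by any $W$--conjugate. By \eqref{eq:perturb}, $\cP$ occurs in $\Ind_\gamma\cQ$ for some $\cQ\in\sP^\gamma$, which is semistable by \ref{S1}. By the claim, $(\gamma,\cQ)$ determines $\cP$. Using the hypothesis and \eqref{eq:components}, we get
\[
\#\sP_t\leqslant\sum_{\gamma}\#\sP^\gamma_{ss}=\sum_\gamma\#\sC^\gamma_{ss}=\#\sC_t,
\]
where $\gamma$ runs over the elements of $\ft_\R/W$ of energy $t$.
\end{proof}

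\subsection{Proof of Theorem \ref{ssec:cc}}\label{ssec:cc-proof}
All local data are massless. By Proposition \ref{ssec:reduction}, it therefore suffices to treat massless $\bD$, with an arbitrary centre. We use induction on $\dim G+\dim N$.

Let $\mathfrak{z}\subset\ft_\R$ be the subspace of elements acting by zero on both $\g$ and $N$. All faces are invariant under translation by $\mathfrak{z}$. So translating $c$ by an element of $\mathfrak{z}$ does not change the energy of any sheaf or component, and we may assume that $c\perp\mathfrak{z}$.

No sheaf or component has energy greater than $\|c\|^2$. If $\en(\gamma)<\|c\|^2$, then $\gamma\notin\mathfrak{z}$, so
\[
\dim G_\gamma+\dim N_\gamma^0<\dim G+\dim N .
\]
By induction and Proposition \ref{ssec:reduction}, $\CC_t$ is bijective for all $t<\|c\|^2$. The whole map $\CC$ is bijective by Proposition \ref{ssec:massless}. Hence so is its last graded piece, in energy $\|c\|^2$. \qed

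\subsection{Bounded weights}\label{ssec:bounded}
Let $\sP^+$ (resp.\ $\sP^-$) be the set of $\cP\in\sP$ such that $|\gamma|$ is bounded above (resp.\ below) on $\Wt(\cP)$. Define $\sC^\pm\subset\sC$ in the same way.

\begin{cor}
The isomorphism $\CC:\Q\sP\to\Q\sC$ maps $\Q(\sP\setminus\sP^\pm)$ onto $\Q(\sC\setminus\sC^\pm)$, for each choice of sign.
\end{cor}

\begin{proof}
We treat the sign $+$; for the other sign, replace $c$ below by $-c$. Choose $B$ such that $|\gamma|\leqslant B$ on every face where the trace is bounded above. In each other face $\sigma$, choose $\gamma_\sigma$ with $|\gamma_\sigma|\geqslant B+1$. Let $c$ be $R$ times the identity, with $R>0$. Then
\[
\en(\gamma)-\|c\|^2=\|\gamma\|^2-2R|\gamma| .
\]
This is at least $-2RB$ on the faces of the first kind. For large $R$, it is less than $-2RB-1$ at every $\gamma_\sigma$. So for $t=\|c\|^2-2RB-1$ we have $\sP_{\leqslant t}=\sP\setminus\sP^+$ and $\sC_{\leqslant t}=\sC\setminus\sC^+$. Now apply Theorem \ref{ssec:cc}.
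\end{proof}

The sets $\sC^\pm$ have a simple description.

\begin{lem}
Let $z\in\Lambda$. The trace is bounded above on $\Wt(z)$ if and only if $z$ is cyclic, and bounded below if and only if $z$ is cocyclic. If $z$ is irreducible, then $\Wt(z)$ is a bounded set.
\end{lem}

\begin{proof}
We have $\gamma\in\Wt(z)$ if and only if there is an increasing $\R$--filtration $F$ of the graded space $V$, whose jumps on each $V_i$ are the eigenvalues of $\gamma$, such that
\[
z_eF^r\subset F^{r+m_e},\qquad z_{e^*}F^r\subset F^{<r-m_e}\qquad(e\in\Omega,\ r\in\R).
\]
The jump on $V_\infty$ is at $0$. Let $B=\dim V\cdot\max_e|m_e|$. If $z$ is cyclic, then $V$ is spanned by the images of $V_\infty$ under paths of length at most $\dim V$, so all jumps are at most $B$. If $z$ is cocyclic, every nonzero homogeneous vector has a nonzero image in $V_\infty$ under such a path, so all jumps are at least $-B$.

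Suppose that $V'\neq V$ is a subrepresentation containing $V_\infty$. For $k>0$, the filtration $(F^r\cap V')+F^{r-k}$ satisfies the same conditions, and its trace is $|\gamma|+k\dim V/V'$. Suppose that $V''\neq0$ is a subrepresentation with $V''_\infty=0$. Then the filtration $F^r+(F^{r+k}\cap V'')$ satisfies them too, and its trace is $|\gamma|-k\dim V''$.
\end{proof}

\section{Proof of the classification}\label{sec:proof}

\subsection{Perturbing the masses}\label{ssec:perturbing}
We return to the integral masses $m$ of Section \ref{ssec:integral}, extended to opposite arrows by \eqref{eq:dualmass}. Fix an irrational number $\eta\in(0,1)$. Then $\bD=(Q,V,(m_e+\eta)_{e\in\Omega})$ is a datum. From now on, the notation of Sections \ref{sec:real} and \ref{sec:cc} refers to it.

An integer is at most $\eta$ if and only if it is at most $0$. So for $\gamma\in\ft_\Z$, the complex $\cS_\gamma$ is the one of Section \ref{ssec:webster}, and
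\begin{equation}\label{eq:filtered}
C_\gamma=\{z\in M:z_hF_\gamma^r\subset F_\gamma^{r+m_h}\text{ for all }h\in\Omega\sqcup\Omega^*,\ r\in\Z\}.
\end{equation}
By Theorem \ref{ssec:webster}, the simple weight modules of our coset are thus indexed by the $\cP\in\sP$ which have an integral weight. The weights of the module attached to $\cP$ are the $W$--orbits in $\Wt(\cP)\cap\ft_\Z$, and its weight spaces are finite--dimensional. The next lemma shows that the new weights do not affect boundedness.

\begin{lem}
If $\cP\in\sP$ has an integral weight and $\cP\notin\sP^\pm$, then $\pm|\gamma|$ is not bounded above on $\Wt(\cP)\cap\ft_\Z$.
\end{lem}

\begin{proof}
Let $\sigma\subset\Wt(\cP)$ be a face on which $\pm|\gamma|$ is not bounded above. The recession cone of $\overline\sigma$ is rational, so it contains some $\nu\in\ft_\Z$ with $\pm|\nu|>0$. Put $\lambda=(\nu,0)$. By Lemma \ref{ssec:ind} (1), for every $\gamma\in\ft_\R$ we have
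\[
\Ind_\lambda\cS_{\gamma|\lambda}\cong\cS_{\gamma+k\nu}\qquad(k\gg0).
\]
Taking $\gamma\in\sigma$ shows that $\cP$ occurs in a complex induced along $\lambda$. By Lemma \ref{ssec:ind} (3), it occurs in $\Ind_\lambda\Res_\lambda\cP$.

Now let $\gamma$ be an integral weight of $\cP$. Then $\cP$ occurs in $\Ind_\lambda\Res_\lambda\cS_\gamma$. By Lemma \ref{ssec:ind} (2), there is $w\in W$ such that $\cP$ occurs in $\cS_{w\gamma+k\nu}$ for all large integers $k$.
\end{proof}

\subsection{Representations with a given profile}\label{ssec:irreducible}
For $\gamma\in\ft_\Z$, let $R_\gamma\subset C_\gamma\cap\mu^{-1}(0)$ be the set of representations with profile $\gamma$.

\begin{lem}
If $R_\gamma$ is nonempty, it is an irreducible variety of dimension $\dim N-\dim G/P_\gamma$.
\end{lem}

\begin{proof}
Let $M^{(d)}\subset M$ consist of the $z$ with $z_hV(r)\subset V(r+m_h+d)$ for all $h$ and $r$. By \eqref{eq:filtered}, $C_\gamma=\bigoplus_{d\leqslant0}M^{(d)}$; this space has dimension $\dim N$. By \eqref{eq:dualmass}, the polarization of $\mu$ maps $M^{(d)}\times M^{(d')}$ to $\g_\gamma^{d+d'-1}$. In particular, $\mu(C_\gamma)\subset\g_\gamma^{<0}$.

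Let $z\in C_\gamma\cap\mu^{-1}(0)$, with component $\bar z\in M^{(0)}$. Then $F_z^r\subset F_\gamma^r$. The image of $F_z^r$ in $F_\gamma^r/F_\gamma^{r-1}$ is spanned by the $\bar z_p(V_\infty)$ with $m(p)=r$. So $z\in R_\gamma$ if and only if $\bar z$ is cyclic.

A cyclic point has trivial stabilizer in $G$, so $d\mu_{\bar z}$ is surjective. Being graded, it maps $M^{(d)}$ onto $\g_\gamma^{d-1}$ for every $d$. Hence $\bar R_\gamma=R_\gamma\cap M^{(0)}$ is smooth and equidimensional. As in Lemma \ref{ssec:strata} (3), $R_\gamma\to\bar R_\gamma$ is a tower of affine bundles, and $R_\gamma$ has dimension $\dim N-\dim\g_\gamma^{<0}$. It remains to show that $\bar R_\gamma$ is connected.

Let $\mathfrak{M}$ be the Nakajima quiver variety, that is, the quotient by $G$ of the cyclic locus of $\mu^{-1}(0)$. Let $\tau\in\C^\times$ act on it by $z_h\mapsto\tau^{m_h}z_h$. At a fixed point this action is realized by a unique cocharacter of $G$, whose conjugacy class is locally constant. Therefore
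\[
\mathfrak{M}^{\C^\times}=\bigsqcup_{\gamma\in\ft_\Z/W}\bar R_\gamma/G_\gamma .
\]
By Kirwan surjectivity \cite[Thm.~1.2 and Cor.~1.5]{MN}, the map $H^*_{G\times\C^\times}(\mathrm{pt})\to H^*_{\C^\times}(\mathfrak{M})$ is surjective. Specialize the parameter of $\C^\times$ to $1$ and apply the localization theorem. We obtain a surjection $\C[\ft]^W\to H^0(\mathfrak{M}^{\C^\times},\C)$. Every function in its image is constant on $\bar R_\gamma/G_\gamma$, since its value is determined by the weights of the tautological bundles. So $\bar R_\gamma/G_\gamma$ is connected. As $G_\gamma$ is connected, so is $\bar R_\gamma$.
\end{proof}

\subsection{The components $Z_\gamma$}\label{ssec:Z}
Let $\mathsf{H}\subset\ft_\Z/W$ be the set of integral profiles. For $\gamma\in\mathsf{H}$, let $Z_\gamma$ be the closure of $GR_\gamma$.

\begin{prop}\leavevmode
\begin{enumerate}[font=\upshape]\itemsep3pt
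\item The map $\gamma\mapsto Z_\gamma$ is a bijection from $\mathsf{H}$ to the set of components in $\sC^+$ which have an integral weight.
\item Every integral weight $\gamma'\notin W\gamma$ of $Z_\gamma$ satisfies $|\gamma'|<|\gamma|$.
\item There is a simple sheaf $\cP_\gamma$ occurring in $\cS_\gamma$ such that $Z_\gamma\subset\Ssupp(\cP_\gamma)$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $\gamma'\in\ft_\Z$, and let $z\in gC_{\gamma'}\cap\mu^{-1}(0)$ be cyclic. Then $F_z^r\subset gF^r_{\gamma'}$ for all $r$. So $F_z$ is a finite filtration of $V$, whose jump on $V_\infty$ is at $0$. Hence $z\in GR_\gamma$ for a unique $\gamma\in\mathsf{H}$, and
\begin{equation}\label{eq:compare}
|\gamma'|\leqslant|\gamma|,\quad\text{with equality if and only if }F_z=gF_{\gamma'} .
\end{equation}
This proves (2).

The map $G\times_{P_\gamma}R_\gamma\to M$ is injective, because $z$ determines $F_z$. By Lemma \ref{ssec:irreducible}, $Z_\gamma\subset\Lambda_\gamma$ is irreducible of dimension $\dim N$. So it is a component of $\Lambda$, and it lies in $\sC^+$ by Lemma \ref{ssec:bounded}. The constructible sets $GR_\gamma$ are disjoint. Hence the $Z_\gamma$ are distinct, and $\mathsf{H}$ is finite. If $Z\in\sC^+$ has an integral weight, its general point is cyclic, and so lies in some $GR_\gamma$. This proves (1).

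For (3), we apply Lemma \ref{ssec:push} to the zero section of $T^*X_\gamma$. Its preimage under $\alpha$ is $G\times_{P_\gamma}(C_\gamma\cap\mu^{-1}(0))$. Let $U$ be the cyclic locus of $M$, minus the sets $\Lambda_{\gamma''}$ with $\gamma''\in\ft_\Z$ and $|\gamma''|>|\gamma|$. Only finitely many distinct closed sets are removed, so $U$ is open. By \eqref{eq:compare}, the part of the preimage over $U$ is $G\times_{P_\gamma}R_\gamma$. Thus $Z_\gamma$ has nonzero coefficient in $\CC(\cS_\gamma)$, and (3) follows.
\end{proof}

\subsection{Proof of Theorem \ref{ssec:main}}
By Sections \ref{ssec:integral} and \ref{ssec:webster}, it suffices to consider the coset fixed there. Let $\mathsf{O}$ be the set of $\cP\in\sP^+$ which have an integral weight. By Lemma \ref{ssec:perturbing}, it indexes the simple weight modules which have a highest weight.

Let $\CC^+:\Q\sP^+\to\Q\sC^+$ be the map obtained from $\CC$ by discarding the components outside $\sC^+$. By Corollary \ref{ssec:bounded} for the sign $+$, it is an isomorphism. Using the corollary for both signs, we see that $\CC$ maps the span of $\sP\setminus(\sP^+\cap\sP^-)$ onto the span of $\sC\setminus(\sC^+\cap\sC^-)$. Passing to the quotients gives
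\begin{equation}\label{eq:first}
\CC^+\big(\Q(\sP^+\setminus\sP^-)\big)=\Q(\sC^+\setminus\sC^-).
\end{equation}

\begin{proof}[Proof of Part (1)]
For each $\gamma\in\mathsf{H}$, choose $\cP_\gamma$ as in Proposition \ref{ssec:Z} (3). By \eqref{eq:wt},
\begin{equation}\label{eq:inclusion}
\gamma\in\Wt(\cP_\gamma)\subset\Wt(Z_\gamma).
\end{equation}
So $\cP_\gamma\in\mathsf{O}$. By Proposition \ref{ssec:Z} (2), $\gamma$ is the only highest weight of the corresponding module. In particular, $\gamma\mapsto\cP_\gamma$ is injective.

On the other hand, $\CC^+$ maps $\Q\mathsf{O}$ into the span of the $Z_\gamma$, by \eqref{eq:wt} and Proposition \ref{ssec:Z} (1). As $\CC^+$ is injective, $\#\mathsf{O}\leqslant\#\mathsf{H}$. Therefore $\mathsf{O}=\{\cP_\gamma:\gamma\in\mathsf{H}\}$, which proves (1). We also obtain
\begin{equation}\label{eq:second}
\CC^+(\Q\mathsf{O})=\Q\{Z_\gamma:\gamma\in\mathsf{H}\}. \qedhere
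\end{equation}
\end{proof}

\begin{proof}[Proof of Part (2)]
Suppose that some $z\in R_\gamma$ is irreducible. Then $\Wt(\cP_\gamma)\subset\Wt(z)$ is bounded, by Lemma \ref{ssec:bounded}. So $L(\gamma)$ has finitely many weights, and is finite--dimensional.

For the converse, intersect the subspaces in \eqref{eq:first} and \eqref{eq:second}. All four are spanned by subsets of the given bases, and $\CC^+$ is bijective. Hence the sets
\[
\{\gamma\in\mathsf{H}:\cP_\gamma\notin\sP^-\}\qquad\text{and}\qquad\{\gamma\in\mathsf{H}:Z_\gamma\notin\sC^-\}
\]
have the same cardinality. By \eqref{eq:inclusion}, the first is contained in the second. So they are equal.

Now suppose that no point of $R_\gamma$ is irreducible. All its points are cyclic, so none is cocyclic. By Lemma \ref{ssec:bounded}, $Z_\gamma\notin\sC^-$. Therefore $\cP_\gamma\notin\sP^-$, and $L(\gamma)$ has infinitely many weights by Lemma \ref{ssec:perturbing}.
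\end{proof}

\section{Consequences and examples}\label{sec:examples}

Here $Q$ and $m\in\C^\Omega$ are again as in Section \ref{ssec:notation}.

\subsection{A condition on the dimension vector}
For a dimension vector $v$ of $Q$, including the vertex $\infty$, set $\mathsf{p}(v)=1-\sum_iv_i^2+\sum_{e\in\Omega}v_{s(e)}v_{t(e)}$. By \cite[Thm.~1.2]{CB}, the preprojective algebra has an irreducible representation of dimension $v$ exactly when $v$ satisfies the conclusion of the following statement.

\begin{cor}
Suppose that $\cA$ has a nonzero finite--dimensional module for some value of the masses. Then the dimension vector $v$ of $V$ is a positive root of $Q$, and $\mathsf{p}(v)>\sum_k\mathsf{p}(v^{(k)})$ for every decomposition $v=\sum_kv^{(k)}$ into two or more positive roots.
\end{cor}

The same condition then holds for the quiver $Q'$ attached in Section \ref{ssec:integral} to any weight of the module. At the classical level, these dimension vectors appear in the study of zero--dimensional symplectic leaves \cite{Leaves}.

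\subsection{The Jordan quiver}
Let $I$ consist of one vertex of dimension $n$, with one loop and $\ell\geqslant1$ arrows from $\infty$. Then $\cA$ is the spherical rational Cherednik algebra of $G(\ell,1,n)$ \cite{KN}. The irreducible points of $\mu^{-1}(0)$ are the ADHM data of framed vector bundles on $\mathbb{P}^2$ of rank $\ell$ and second Chern class $n$. The finite--dimensional irreducible $\cA$--modules are therefore indexed by the profiles of such data. This holds at every parameter, including those where $\cA$ is not Morita equivalent to the full Cherednik algebra.

\subsection{A wild example}
Let $I$ consist of one vertex of dimension $2$, with $g$ loops of masses $m_1,\dots,m_g$ and one arrow from $\infty$ of mass $0$. The classical Coulomb branch is a Slodowy slice in the nilpotent cone of $\mathfrak{sp}_{2g}$ \cite{FG}. For each $j$ with $m_j\in\Z$, put $n_j=\max(m_j,-1-m_j)$. Let $D\subset\Z_{\geqslant0}$ be the set of these numbers.

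\begin{prop}
The highest weights of the finite--dimensional irreducible $\cA$--modules are the $\operatorname{diag}(0,d)$, where $d$ is an element of $D$ other than the smallest.
\end{prop}

\begin{proof}
Write $a:V_\infty\to\C^2$ and $b:\C^2\to V_\infty$ for the framing maps. Their masses are $0$ and $-1$. Let $z$ be irreducible with profile $\gamma$. The associated graded of $z$ is cyclic, so $\gamma$ has eigenvalues $0$ and $d$, where $d$ is the mass of a loop of the double. Since $b\neq0$, we have $d\in\Z_{>0}$. Hence $d\in D$, and the loops of non-integral mass act by zero.

For $m_j\in\Z$, let $x_j$ and $y_j$ be the two opposite loops, of masses $n_j$ and $-1-n_j$. After changing signs, the relation reads $\sum_j[x_j,y_j]+ab=0$. The map $y_j$ lowers the filtration by more than $n_j$, so $y_j=0$ if $n_j\geqslant d$. Since $ab\neq0$, some $n_j$ is less than $d$.

Conversely, suppose that $n_j<n_k=d$. Set
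\[
a=\begin{pmatrix}1\\0\end{pmatrix},\quad
b=\begin{pmatrix}0&1\end{pmatrix},\quad
x_k=\begin{pmatrix}0&0\\1&0\end{pmatrix},\quad
x_j=\begin{pmatrix}1&0\\0&0\end{pmatrix},\quad
y_j=\begin{pmatrix}0&-1\\0&0\end{pmatrix},
\]
and let the other loops act by zero. This is an irreducible point of $\mu^{-1}(0)$ with profile $\operatorname{diag}(0,d)$. The result now follows from Theorem \ref{ssec:main}.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BKT} P.~Baumann, J.~Kamnitzer and P.~Tingley, \emph{Affine Mirkovi\'c--Vilonen polytopes}, Publ. Math. IH\'ES \textbf{120} (2014).

\bibitem{BLPW} T.~Braden, A.~Licata, N.~Proudfoot and B.~Webster, \emph{Quantizations of conical symplectic resolutions II: category $\mathcal{O}$ and symplectic duality}, Ast\'erisque \textbf{384} (2016).

\bibitem{BFN1} A.~Braverman, M.~Finkelberg and H.~Nakajima, \emph{Towards a mathematical definition of Coulomb branches of $3$-dimensional $\mathcal{N}=4$ gauge theories, II}, Adv. Theor. Math. Phys. \textbf{22} (2018).

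\bibitem{BFN2} A.~Braverman, M.~Finkelberg and H.~Nakajima, \emph{Coulomb branches of $3d$ $\mathcal{N}=4$ quiver gauge theories and slices in the affine Grassmannian}, Adv. Theor. Math. Phys. \textbf{23} (2019).

\bibitem{BK} J.~Brundan and A.~Kleshchev, \emph{Representations of shifted Yangians and finite $W$-algebras}, Mem. Amer. Math. Soc. \textbf{196} (2008).

\bibitem{CG} N.~Chriss and V.~Ginzburg, \emph{Representation theory and complex geometry}, Birkh\"auser, 1997.

\bibitem{CB} W.~Crawley-Boevey, \emph{Geometry of the moment map for representations of quivers}, Compositio Math. \textbf{126} (2001).

\bibitem{FG} M.~Finkelberg and E.~Goncharov, \emph{Coulomb branch of a multiloop quiver gauge theory}, Funct. Anal. Appl. \textbf{53} (2019).

\bibitem{Ful} W.~Fulton, \emph{Intersection theory}, second edition, Springer, 1998.

\bibitem{Hen} L.~Hennecart, \emph{Geometric realisations of the unipotent enveloping algebra of a quiver}, Adv. Math. \textbf{441} (2024), arXiv:2209.06552.

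\bibitem{KTWWY1} J.~Kamnitzer, P.~Tingley, B.~Webster, A.~Weekes and O.~Yacobi, \emph{Highest weights for truncated shifted Yangians and product monomial crystals}, J. Comb. Algebra \textbf{3} (2019).

\bibitem{KTWWY2} J.~Kamnitzer, P.~Tingley, B.~Webster, A.~Weekes and O.~Yacobi, \emph{On category $\mathcal{O}$ for affine Grassmannian slices and categorified tensor products}, Proc. Lond. Math. Soc. \textbf{119} (2019).

\bibitem{KWWY} J.~Kamnitzer, B.~Webster, A.~Weekes and O.~Yacobi, \emph{Lie algebra actions on module categories for truncated shifted Yangians}, Forum Math. Sigma \textbf{12} (2024).

\bibitem{KaSa} M.~Kashiwara and Y.~Saito, \emph{Geometric construction of crystal bases}, Duke Math. J. \textbf{89} (1997).

\bibitem{KaSc} M.~Kashiwara and P.~Schapira, \emph{Sheaves on manifolds}, Springer, 1990.

\bibitem{Kem} G.~Kempf, \emph{Instability in invariant theory}, Ann. of Math. \textbf{108} (1978).

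\bibitem{Kir} F.~Kirwan, \emph{Cohomology of quotients in symplectic and algebraic geometry}, Princeton University Press, 1984.

\bibitem{KN} R.~Kodera and H.~Nakajima, \emph{Quantized Coulomb branches of Jordan quiver gauge theories and cyclotomic rational Cherednik algebras}, Proc. Sympos. Pure Math. \textbf{98} (2018).

\bibitem{Los} I.~Losev, \emph{Supports of simple modules in cyclotomic Cherednik categories $\mathcal{O}$}, Adv. Math. \textbf{377} (2021).

\bibitem{Lus1} G.~Lusztig, \emph{Quivers, perverse sheaves, and quantized enveloping algebras}, J. Amer. Math. Soc. \textbf{4} (1991).

\bibitem{Lus2} G.~Lusztig, \emph{Introduction to quantum groups}, Birkh\"auser, 1993.

\bibitem{MN} K.~McGerty and T.~Nevins, \emph{Kirwan surjectivity for quiver varieties}, Invent. Math. \textbf{212} (2018), arXiv:1610.08121.

\bibitem{MV} I.~Musson and M.~Van den Bergh, \emph{Invariants under tori of rings of differential operators and related topics}, Mem. Amer. Math. Soc. \textbf{136} (1998).

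\bibitem{Nak} H.~Nakajima, \emph{Quiver varieties and tensor products}, Invent. Math. \textbf{146} (2001).

\bibitem{OAI} OpenAI, \emph{The equivariant cohomological Hikita conjecture for arbitrary quivers}, preprint (2026), \texttt{github.com/openai/math}.

\bibitem{SV} P.~Shan and E.~Vasserot, \emph{Heisenberg algebras and rational double affine Hecke algebras}, J. Amer. Math. Soc. \textbf{25} (2012).

\bibitem{Leaves} \emph{Symplectic leaves of Coulomb branches}, preprint (2026), arXiv:2612.35032.

\bibitem{TW} P.~Tingley and B.~Webster, \emph{Mirkovi\'c--Vilonen polytopes and Khovanov--Lauda--Rouquier algebras}, Compos. Math. \textbf{152} (2016).

\bibitem{VV} M.~Varagnolo and E.~Vasserot, \emph{The non symmetric Hikita conjecture}, arXiv:2611.27331.

\bibitem{WebK} B.~Webster, \emph{Koszul duality between Higgs and Coulomb categories $\mathcal{O}$}, arXiv:1611.06541.

\bibitem{WebO} B.~Webster, \emph{On generalized category $\mathcal{O}$ for a quiver variety}, Math. Ann. \textbf{368} (2017).

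\bibitem{WebW} B.~Webster, \emph{Weighted Khovanov--Lauda--Rouquier algebras}, Doc. Math. \textbf{24} (2019).

\bibitem{WebGT} B.~Webster, \emph{Gelfand--Tsetlin modules in the Coulomb context}, Ann. Represent. Theory \textbf{1} (2024), arXiv:1904.05415.

\bibitem{Wee} A.~Weekes, \emph{Generators for Coulomb branches of quiver gauge theories}, arXiv:1903.07734.

\end{thebibliography}

\end{document}
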